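\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\newtheorem{prob}[theo]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\esp}{\mathbb{E}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\wass}{\operatorname{W}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\na}{\mathrm{na}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Degenerations of random matrix products]{Optimal transportation and degenerations of random matrix products}
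\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lyapunov exponents of a random walk on a finitely generated group along degenerating linear representations. In every dimension, and with only a first moment, we prove that the normalized exponents extend continuously to the compactified character variety. In particular, the asymptotic formula of Dujardin and Favre for meromorphic families in $\SL_2(\C)$ holds in $\GL_d(\C)$. We then use contraction in Wasserstein distances, with an exponent that vanishes with the parameter, to study the error term in this formula. Under an exponential moment and for families defined over the algebraic numbers, it is bounded, and it converges at each gap of the spectrum. For other families it can tend to $-\infty$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

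Let $\Gamma$ be a group with a finite symmetric generating set $S$ and word length $|\cdot|$, and let $\mu$ be a probability measure on $\Gamma$. We always assume that the support of $\mu$ generates $\Gamma$ as a group and that $\sum_g |g|\mu(g)<\infty$. We say that $\mu$ has an \emph{exponential moment} if $\sum_g e^{\xi|g|}\mu(g)<\infty$ for some $\xi>0$. Let $g_1,g_2,\dots$ be independent with law $\mu$, and set $\gamma_n=g_n\cdots g_1$.

A representation $\rho:\Gamma\to\GL_d(\C)$ turns this walk into a random product of matrices, hence into an iterated function system on projective space. Its \emph{Lyapunov exponents} $\lambda_1(\rho)\ge\dots\ge\lambda_d(\rho)$ are defined through their partial sums
\[
\Lambda_p(\rho)=\lambda_1(\rho)+\dots+\lambda_p(\rho)=\lim_{n\to\infty}\frac1n\,\esp\log\lVert\wedge^p\rho(\gamma_n)\rVert .
\]

We are interested in their behavior when $\rho$ goes to infinity. The model case is a \emph{meromorphic family}, that is, a representation $\rho:\Gamma\to\GL_d(\M)$, where $\M$ is the field of germs of meromorphic functions at $0\in\C$. For small $t\ne0$ it specializes to a complex representation $\rho_t$, whose natural scale is
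\[T=T(t)=\log(1/|t|).\]
The field $\M$ carries the non-Archimedean absolute value $e^{-\ord f}$, so $\rho$ has exponents $\lambda_p^\na$ and partial sums $\Lambda_p^\na$ of its own. For families in $\SL_2$, Dujardin and Favre \cite{DF} proved that
\begin{equation}\label{e:DF}
\lambda_1(\rho_t)=\lambda_1^\na\, T+o(T)\qquad\text{as }t\to0 .
\end{equation}
Their work leaves two problems open. Does \eqref{e:DF} hold in higher dimension? Is the error term bounded, or even continuous at $t=0$, for a non-elementary family?

This article answers both. The answers are collected in Corollary~\ref{c:main} at the end of this introduction; the more general statements behind them appear in the body of the text.

\subsection{Relation to earlier work}

Continuity of $\lambda_1$ under an irreducibility assumption is due to Furstenberg and Kifer \cite{FK} and to Hennion \cite{Hen}, and H\"older continuity to Le Page \cite{LP}. For compactly supported laws, irreducibility was removed by Bocker and Viana \cite{BV} in dimension two and by Avila, Eskin and Viana \cite{AEV} in general. Moduli of continuity were then obtained in \cite{TV,LV,Bar}. These results concern perturbations of a fixed system. Theorem~\ref{th:uniform} below is uniform over \emph{all} representations, with an error proportional to their size. For finitely supported $\mu$ and bounded sets of representations it follows from \cite{AEV}. Its content lies in unbounded sets, and in measures of infinite support.

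The results on degenerations that we know of are in rank one. Besides \cite{DF}, which works on the Berkovich projective line, let us mention \cite{AGG}, where limiting actions on trees are used to show that the drift is proper on Teichm\"uller space. In Section~\ref{s:uniform} we treat every dimension and every sequence converging in the compactification of Morgan and Shalen \cite{MS} and Parreau \cite{Par}.

The question of the error term has a history in complex and arithmetic dynamics, going back to Tate's theorem on the variation of canonical heights \cite{Tate}. Favre \cite{Fav} proved the analogue of \eqref{e:DF} for endomorphisms of projective space. The error term is continuous for polynomials by Favre and Gauthier \cite{FG}, and it can be discontinuous for rational maps by DeMarco and Okuyama \cite{DO}. Section~\ref{s:error} shows that for random products the answer depends on the arithmetic of the coefficients.

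Our approach to the error term comes from Kloeckner \cite{Klo}. When an iterated function system contracts on $L^q$ average, applying the same random map to both coordinates of a coupling shows that its dual transfer operator contracts the Wasserstein distance of exponent $q$. Information on the stationary measure then follows by duality, and $q$ may be as small as one likes. In Section~\ref{s:contraction} we take the exponent proportional to $1/T$. The contraction then becomes \emph{uniform in $t$}, although the maps themselves degenerate. Contraction on average of projective actions goes back to Le Page, and the growth estimate that feeds it (Lemma~\ref{l:growth}) adapts an argument of \cite{FK} to a field which is not locally compact.

Several questions are left aside. We obtain no rate in Theorem~\ref{th:uniform}, we keep $\mu$ fixed, and we study the error term only for one-parameter families.

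\subsection{Meromorphic families}

We call a meromorphic family \emph{algebraic} if its matrix entries are algebraic over $\Qb(t)$. This holds, for example, if they are rational functions with algebraic coefficients.

\begin{coro}\label{c:main}
Let $\rho:\Gamma\to\GL_d(\M)$ be a meromorphic family.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $p$, we have $\lambda_p(\rho_t)=\lambda_p^\na T+o(T)$ as $t\to0$.
\item If $\rho$ is algebraic and $\mu$ has an exponential moment, then
\[\lambda_p(\rho_t)=\lambda_p^\na T+O(1)\qquad\text{for every }p.\]
If moreover $\lambda_p^\na>\lambda_{p+1}^\na$, there are $\beta\in\mathbb{R}$ and $\kappa>0$ such that
\[\Lambda_p(\rho_t)=\Lambda_p^\na T+\beta+O(|t|^\kappa).\]
\item Algebraicity cannot be dropped. For the simple random walk on the free group of rank two, there is a non-elementary family in $\SL_2(\mathbb{R}[t,t^{-1}])$ with $\lambda_1^\na>0$ and $\lambda_1(\rho_t)-\lambda_1^\na T\to-\infty$.
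\end{enumerate}
\end{coro}

The three items are proved in Corollary~\ref{c:limit}, Theorem~\ref{th:error} and Proposition~\ref{p:liouville} respectively.

\section{Notation, Wasserstein distances and limit fields}\label{s:notation}

\subsection{Exponents}

Let $\rho$ be a representation of $\Gamma$ on a finite-dimensional normed space over a field with a non-trivial absolute value. Unless otherwise stated, $\C^d$ has its Hermitian norm and $\M^d$ the maximum norm. We set
\[
F_n(\rho)=\esp\log\lVert\rho(\gamma_n)\rVert,\qquad L(\rho)=1+\max_{s\in S}\log\lVert\rho(s)\rVert\ge1 .
\]
Then $\bigl|\log(\lVert\rho(\gamma)v\rVert/\lVert v\rVert)\bigr|\le L(\rho)|\gamma|$ for all $v\ne0$. The sequence $F_n$ is subadditive, so $\lambda_1(\rho)=\lim F_n/n=\inf F_n/n$. By Kingman's theorem, $\frac1n\log\lVert\rho(\gamma_n)\rVert\to\lambda_1(\rho)$ almost surely and in $L^1$. Also $\Lambda_p(\rho)=\lambda_1(\wedge^p\rho)$. Over a complete field all norms are equivalent, and the exponents do not depend on the norm.

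We recall a classical fact.

\begin{lemm}\label{l:blocks}
If $\rho$ is block triangular with diagonal blocks $\sigma_i$, then $\lambda_1(\rho)=\max_i\lambda_1(\sigma_i)$.
\end{lemm}

\begin{proof}
The inequality $\ge$ is clear. Conjugating by a diagonal matrix multiplies the off-diagonal blocks by positive powers of an arbitrary scalar $z\neq0$, and does not change $\lambda_1$. As $|z|\to0$, dominated convergence gives $\lambda_1(\rho)\le F_n(\bigoplus\sigma_i)/n$. By Kingman's theorem the right-hand side tends to $\max_i\lambda_1(\sigma_i)$.
\end{proof}

\subsection{Wasserstein distances}

On $\mathbb{P}=\mathbb{P}^{d-1}(\C)$ we use the distance
\[\dist([u],[v])=\frac{\lVert u\wedge v\rVert}{\lVert u\rVert\lVert v\rVert}\le1 .\]
For $\alpha\in(0,1]$, the Wasserstein distance $\wass_\alpha(\nu,\nu')$ is the infimum of $\int\dist(x,y)^\alpha\dd\pi(x,y)$ over all couplings $\pi$ of $\nu$ and $\nu'$. It metrizes weak convergence, and $\wass_1\le\wass_\alpha\le1$. We shall use the easy half of Kantorovich duality: if $|\varphi(x)-\varphi(y)|\le H\dist(x,y)^\alpha$ for all $x,y$, then
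\begin{equation}\label{e:duality}
\Bigl|\int\varphi\dd\nu-\int\varphi\dd\nu'\Bigr|\le H\wass_\alpha(\nu,\nu').
\end{equation}
See \cite{Vil} for these facts.

\subsection{Limit fields}\label{ss:limit}

The following construction is due to Robinson; see \cite{Par} for its use in the study of degenerating representations. Fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$ and numbers $T_k\ge1$. Given complex normed spaces $V_k$ of dimension $d$, consider the sequences $v=(v_k)$ for which
\[\lVert v\rVert:=\lim\nolimits_\omega\lVert v_k\rVert^{1/T_k}\]
is finite. Let $V_\infty$ be their quotient by the sequences with $\lVert v\rVert=0$.

For $V_k=\C$ we obtain a field $K$ with an absolute value. It is non-trivial, since $(e^{-T_k})$ has absolute value $1/e$. The field is complete, as is every ultralimit of metric spaces. It is algebraically closed, because the roots of a monic complex polynomial are bounded by one plus the largest modulus of a coefficient. In general, choosing an Auerbach basis in each $V_k$ shows that $V_\infty$ is a normed $K$-vector space of dimension $d$.

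Operators $A_k$ on $V_k$ with $\lVert A_k\rVert\le e^{CT_k}$ induce an operator $A$ on $V_\infty$, of norm $\lim_\omega\lVert A_k\rVert^{1/T_k}$. Characteristic polynomials pass to the limit, so the eigenvalues of $A$ are the classes of the sequences of eigenvalues of $A_k$. In particular, representations $\rho_k$ on $V_k$ with $L(\rho_k)\le CT_k$ have a \emph{limit} $\rho_\infty$ on $V_\infty$. The first moment assumption makes the tails of the series defining $F_n(\rho_k)/T_k$ uniformly small, so
\begin{equation}\label{e:Fn}
\lim\nolimits_\omega F_n(\rho_k)/T_k=F_n(\rho_\infty).
\end{equation}
The same holds for expectations of $\log\lVert\rho_k(\gamma_n)v_k\rVert$ with unit vectors $v_k$.

For a meromorphic family one has $L(\rho_t)\le CT$ for small $t$. If $t_k\to0$ and $T_k=T(t_k)$, then $f\mapsto(f(t_k))$ is an isometric embedding of $\M$ into $K$. The limit of $\rho_{t_k}$ is then $\rho$ itself, with scalars extended to $K$.

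\section{Uniform approximation of the exponents}\label{s:uniform}

\subsection{Growth on average}

The difficulty in \eqref{e:DF} is to exchange the limits $n\to\infty$ and $t\to0$. The next result does this once and for all.

\begin{theo}\label{th:uniform}
For every $d\ge1$ and $\eta>0$ there is $n_0$ such that, for all $n\ge n_0$ and all representations $\rho:\Gamma\to\GL_d(\C)$,
\[0\le\frac1nF_n(\rho)-\lambda_1(\rho)\le\eta\,L(\rho).\]
\end{theo}

We need two lemmas. The first shows that all vectors grow at the top rate in bounded time, provided the limit has no slow invariant subspace. The second shows that a change of norms always achieves this.

\begin{lemm}\label{l:growth}
Let $\rho_k$ be representations on normed spaces $V_k$ of dimension $d$, with $L(\rho_k)\le CT_k$. Assume that $\rho_\infty$ has top exponent at least $\lambda$ on every non-zero invariant subspace of $V_\infty$. Then for every $\eta>0$ there is $n\ge1$ such that, for $\omega$-almost all $k$,
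\begin{equation}\label{e:growth}
\esp\log\frac{\lVert\rho_k(\gamma_n)v\rVert}{\lVert v\rVert}\ge n(\lambda-\eta)T_k\qquad\text{for all }v\in V_k\setminus\{0\}.
\end{equation}
\end{lemm}

\begin{proof}
For $v\in V_\infty\setminus\{0\}$ let $f_v(\gamma)=\log(\lVert\rho_\infty(\gamma)v\rVert/\lVert v\rVert)$. Let $X$ be the set of all these functions, viewed in the compact metrizable space $\prod_\gamma[-C|\gamma|,C|\gamma|]$.

We first check that $X$ is closed. Suppose $f_{v^j}\to f$, and represent each $v^j$, after rescaling, by unit vectors $v^j_k$. Let $U_j\in\omega$ be the set of $k\ge j$ such that
\[\bigl|T_k^{-1}\log\lVert\rho_k(\gamma)v^j_k\rVert-f_{v^j}(\gamma)\bigr|<1/j\qquad\text{whenever }|\gamma|\le j.\]
Let $j(k)$ be the largest $j$ with $k\in U_j$, or $1$ if there is none. Then $j(k)\to\infty$ along $\omega$, so $f=f_v$ for $v=(v_k^{j(k)})$.

The group acts continuously on $X$ by $(g\cdot f)(\gamma)=f(\gamma g)-f(g)$. The function $\varphi(f)=\sum_g\mu(g)f(g)$ is continuous, and
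\[f(\gamma_n)=\sum_{j<n}(\gamma_j\cdot f)(g_{j+1}),\qquad \esp f(\gamma_n)=\sum_{j<n}\esp\,\varphi(\gamma_j\cdot f).\]
Suppose that for every $n$ some $f_n\in X$ satisfies $\esp f_n(\gamma_n)\le n(\lambda-\eta/2)$. Average the laws of $\gamma_j\cdot f_n$ over $j<n$ and take a limit point. This gives a stationary measure $m$ on $X$ with $\int\varphi\dd m<\lambda$, which we may choose extremal. The associated skew product is then ergodic \cite[Chapter~I]{Kif}. By Birkhoff's theorem, some $f\in X$ satisfies $f(\gamma_n)/n\to\int\varphi\dd m<\lambda$ almost surely. Hence the subspace
\[
W=\Bigl\{v\in V_\infty:\ \limsup_n\tfrac1n\log\lVert\rho_\infty(\gamma_n)v\rVert<\lambda\ \text{ almost surely}\Bigr\}
\]
is non-zero. Conditioning on $g_1$ shows that $W$ is invariant under the support of $\mu$, hence under $\Gamma$. Using a basis of $W$, we see that the top exponent on $W$ is less than $\lambda$, a contradiction.

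So there is $n$ with $\esp f_v(\gamma_n)>n(\lambda-\eta/2)$ for all $v\neq0$. If \eqref{e:growth} failed for $\omega$-almost all $k$, unit vectors witnessing this failure would define a vector $v$ with $\esp f_v(\gamma_n)\le n(\lambda-\eta)$.
\end{proof}

The norms in the next lemma are modeled on the construction of Rota and Strang \cite{RS} and on the observability norms of linear systems theory. They measure a vector by what its orbit shows to a fixed projection.

\begin{lemm}\label{l:norm}
Let $\rho_k:\Gamma\to\GL_d(\C)$ satisfy $L(\rho_k)\le T_k$. For $\omega$-almost all $k$, there is a non-zero quotient $\rho_k'$ of $\rho_k$, with a norm $N_k$ on its space, such that $L(\rho'_k)\le3T_k$ and the following holds. The limit $\rho'_\infty$ has top exponent at least $\lambda_1(\rho_\infty)$ on every non-zero invariant subspace.
\end{lemm}

\begin{proof}
Let $\sigma_1,\dots,\sigma_r$ be the distinct composition factors of $\rho_\infty$. By Lemma~\ref{l:blocks} we may assume $\lambda_1(\sigma_1)=\lambda_1(\rho_\infty)$. Since $K$ is algebraically closed, Jacobson's density theorem gives $P$ in the group algebra $K[\Gamma]$ with $\sigma_1(P)=\mathrm{Id}$ and $\sigma_i(P)=0$ for $i\ge2$.

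Lift the coefficients of $P$ to obtain $P_k\in\C[\Gamma]$, and set $A_k=\rho_k(P_k)$. The eigenvalues of $\rho_\infty(P)$ are $0$ or $1$, and $1$ occurs. So for $\omega$-almost all $k$, every eigenvalue of $A_k$ is within $1/4$ of $0$ or of $1$, and the latter case occurs. Let $\Pi_k\ne0$ be the spectral projection of $A_k$ for the eigenvalues near $1$. On its range, $A_k$ has norm at most $e^{CT_k}$ and determinant at least $2^{-d}$ in modulus. Its inverse there has norm at most $e^{C'T_k}$, whence
\begin{equation}\label{e:Pi}
\lVert\Pi_kv\rVert\le e^{C'T_k}\lVert\Pi_kA_kv\rVert\qquad\text{for all }v\in\C^d.
\end{equation}

Define
\[N_k(v)=\sup_{\gamma\in\Gamma}e^{-2T_k|\gamma|}\,\lVert\Pi_k\rho_k(\gamma)v\rVert .\]
This is a finite, non-zero seminorm. For $s\in S$ it satisfies $N_k(\rho_k(s)v)\le e^{2T_k}N_k(v)$. Writing each $\gamma\neq1$ as $\gamma's$ with $|\gamma'|=|\gamma|-1$, we also get
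\begin{equation}\label{e:max}
\lVert\Pi_kv\rVert\le N_k(v)\le\max\Bigl(\lVert\Pi_kv\rVert,\ e^{-2T_k}\max_{s\in S}N_k(\rho_k(s)v)\Bigr).
\end{equation}
The kernel of $N_k$ is invariant. We let $\rho_k'$ be the representation on the quotient, whose dimension is the same for $\omega$-almost all $k$. Let $N$ be the limit norm. By the first inequality in \eqref{e:max}, $Q(v)=\lim_\omega\lVert\Pi_kv_k\rVert^{1/T_k}$ is well defined on the limit space. From \eqref{e:Pi} and \eqref{e:max} we obtain
\begin{equation}\label{e:Q}
\begin{split}
Q(v)&\le e^{C'}N(\rho'_\infty(P)v),\\
N(v)&\le\max\Bigl(Q(v),\ e^{-2}\max_{s\in S}N(\rho'_\infty(s)v)\Bigr).
\end{split}
\end{equation}

Let $W$ be an irreducible invariant subspace for $\rho'_\infty$. It suffices to show that $W\simeq\sigma_1$.

First, $W$ is isomorphic to some $\sigma_i$. Otherwise the density theorem gives $R\in K[\Gamma]$ acting as the identity on $W$ and as zero in every $\sigma_i$. Then $\rho_\infty(R)$ is nilpotent while $\rho'_\infty(R)$ has the eigenvalue $1$. This is impossible: $\rho'_k$ is a quotient of $\rho_k$, and eigenvalues pass to the limit.

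Suppose now that $W\simeq\sigma_i$ with $i\ge2$. Then $P$ vanishes on $W$, and so does $Q$ by \eqref{e:Q}. Fix $v\in W\setminus\{0\}$. Iterating the second inequality of \eqref{e:Q}, we find for each $n$ an element $\gamma$ with $|\gamma|\le n$ and $N(\rho'_\infty(\gamma)v)\ge e^{2n}N(v)$. But $\sigma_i$ is a subquotient of $\rho_\infty$, whose generators have norm at most $e$. By equivalence of norms, $N(\rho'_\infty(\gamma)v)=O(e^{|\gamma|})$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:uniform}]
Suppose that the upper bound fails for some $n_k\to\infty$ and $\rho_k$. Take $T_k=L(\rho_k)$ and $\lambda=\lambda_1(\rho_\infty)$. For fixed $m$, subadditivity gives
\[F_{n_k}(\rho_k)/n_k\le F_m(\rho_k)/m+O(mT_k/n_k).\]
By \eqref{e:Fn}, letting $m\to\infty$, we get $\lim_\omega F_{n_k}(\rho_k)/(n_kT_k)\le\lambda$.

By Lemmas~\ref{l:norm} and \ref{l:growth}, there is $n$ such that \eqref{e:growth} holds for $\rho_k'$, with $\eta/2$ in place of $\eta$, for $\omega$-almost all $k$. Applying it to independent blocks of length $n$ gives
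\[\lambda_1(\rho_k)\ge\lambda_1(\rho_k')\ge(\lambda-\eta/2)T_k .\]
These two estimates contradict $F_{n_k}(\rho_k)/n_k-\lambda_1(\rho_k)>\eta T_k$.
\end{proof}

\subsection{The exponents at infinity}

\begin{coro}\label{c:limit}
If $\rho_k:\Gamma\to\GL_d(\C)$ satisfy $L(\rho_k)\le CT_k$, then $\lim_\omega\lambda_p(\rho_k)/T_k=\lambda_p(\rho_\infty)$ for all $p$. In particular each $\lambda_p$ is continuous on $\operatorname{Hom}(\Gamma,\GL_d(\C))$, and $\lambda_p(\rho_t)/T\to\lambda_p^\na$ for every meromorphic family.
\end{coro}

\begin{proof}
For $p=1$, combine Theorem~\ref{th:uniform} with \eqref{e:Fn} and let $n\to\infty$. For other $p$, use exterior powers. Continuity is the case $T_k=1$, where $K=\C$. The last claim is the case $T_k=T(t_k)$, for an arbitrary sequence $t_k\to0$.
\end{proof}

The limit can also be expressed in terms invariant under conjugation. Let $r(A)$ denote the spectral radius of $A$.

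\begin{coro}\label{c:boundary}
Let $\rho_k:\Gamma\to\GL_d(\C)$ and $T_k\to\infty$. Assume that $T_k^{-1}\log r(\rho_k(\gamma))$ has a finite limit $\ell(\gamma)$ for every $\gamma\in\Gamma$. Then
\[
\lim_{k\to\infty}\frac{\lambda_1(\rho_k)}{T_k}=\lim_{n\to\infty}\frac1n\,\esp\max_{|w|\le d^2}\ell(w\gamma_n).
\]
\end{coro}

\begin{proof}
By Bochi's inequality \cite{Boc}, there are constants $C_d$ and $j_d$ such that the joint spectral radius of any finite set of $d\times d$ matrices is at most $C_d\max r(A)^{1/j}$, the maximum being over products $A$ of $j\le j_d$ of these matrices. So the joint spectral radius of $\rho_k(S)$ is at most $e^{CT_k}$. By \cite{RS}, there is a norm in which all elements of $\rho_k(S)$ have norm at most $2e^{CT_k}$. Every norm on $\C^d$ is within a factor $d$ of a Hermitian one. After conjugation we may therefore assume $L(\rho_k)\le C'T_k$.

For any ultrafilter we now have $r(\rho_\infty(\gamma))=e^{\ell(\gamma)}$. Let $\sigma$ be a composition factor with $\lambda_1(\sigma)=\lambda_1(\rho_\infty)$. By Burnside's theorem the matrices $\sigma(w)$ with $|w|\le d^2$ span the full matrix algebra. Hence, for constants $c,C>0$ and all $\gamma$,
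\[
c\lVert\sigma(\gamma)\rVert\le\max_{|w|\le d^2}|\tr\sigma(w\gamma)|\le d\max_{|w|\le d^2}e^{\ell(w\gamma)}\le C\lVert\rho_\infty(\gamma)\rVert .
\]
So the right-hand side of the statement equals $\lambda_1(\rho_\infty)$. As the ultrafilter is arbitrary, Corollary~\ref{c:limit} concludes the proof.
\end{proof}

\begin{rema}
A sequence in the $\SL_d(\C)$ character variety converges to a boundary point of the compactification of \cite{MS,Par} when the logarithms of the moduli of the eigenvalues of each $\rho_k(\gamma)$ converge after a common normalization $T_k\to\infty$. Corollary~\ref{c:boundary} then applies to every exterior power. Thus the normalized Lyapunov spectrum converges, and its limit depends only on the limiting length function.
\end{rema}

\section{Contraction with a vanishing exponent}\label{s:contraction}

In this section $\mu$ has an exponential moment, and $\rho$ is a meromorphic family with $d\ge2$ satisfying
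\begin{equation}\label{e:hyp}
\rho(\Gamma)\text{ spans the algebra of $d\times d$ matrices over $\M$},\qquad\lambda_1^\na>\lambda_2^\na .
\end{equation}
Constants may depend on $\mu$ and $\rho$, but never on $t$ or $n$. We consider only small $t$, for which $T\ge1$ and $L(\rho_t)\le CT$.

\subsection{The dual transfer operator}

For a probability measure $\nu$ on $\mathbb{P}$, set
\[\opL_t^*\nu=\sum_g\mu(g)\,\rho_t(g)_*\nu .\]
Let $e_1$ be the first basis vector, $x_0=[e_1]$, and $G_n(t)=\esp\log\lVert\rho_t(\gamma_n)e_1\rVert$.

\begin{theo}\label{th:contraction}
Assume \eqref{e:hyp}. There are $q,\theta\in(0,1)$ and $C,t_1>0$ such that the following holds for $0<|t|<t_1$, with $\alpha=q/T$. For all $n\ge0$ and all probability measures $\nu,\nu'$ on $\mathbb{P}$,
\begin{equation}\label{e:contraction}
\wass_\alpha(\opL_t^{*n}\nu,\opL_t^{*n}\nu')\le C\theta^n\wass_\alpha(\nu,\nu').
\end{equation}
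In particular $\opL_t^*$ has a unique stationary measure $\nu_t$. Moreover,
\begin{equation}\label{e:increment}
\bigl|\lambda_1(\rho_t)-\bigl(G_{n+1}(t)-G_n(t)\bigr)\bigr|\le CT\theta^n .
\end{equation}
\end{theo}

We first verify contraction on average, and then the regularity of the observable whose integral is $\lambda_1$.

\begin{lemm}\label{l:average}
For every small enough $q>0$ there are $\theta<1$ and $C$ such that, for all small $t$, all $n$ and all $x,y\in\mathbb{P}$,
\[\esp\dist\bigl(\rho_t(\gamma_n)x,\rho_t(\gamma_n)y\bigr)^{q/T}\le C\theta^n\dist(x,y)^{q/T}.\]
\end{lemm}

\begin{proof}
Let $\eta=(\lambda_1^\na-\lambda_2^\na)/8$. We claim that for some $m$ and all small $t$,
\begin{equation}\label{e:m}
\esp\log\lVert\rho_t(\gamma_m)u\rVert\ge m(\lambda_1^\na-\eta)T\qquad\text{for all unit vectors }u.
\end{equation}
Note that \eqref{e:m} for $m$ implies \eqref{e:m} for all its multiples, at the same $t$. If the claim is false, choose $t_k\to0$ such that \eqref{e:m} fails at $t_k$ for $m=k!$. By \eqref{e:hyp}, the limit of $\rho_{t_k}$ is irreducible over $K$, with top exponent $\lambda_1^\na$. Lemma~\ref{l:growth} gives one $n$ for which \eqref{e:m} holds at $t_k$ for $\omega$-almost all $k$. Since $n$ divides $k!$ for $k\ge n$, this is a contradiction.

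Replace $m$ by a multiple for which $F_m(\wedge^2\rho)\le m(\Lambda_2^\na+\eta)$. Then $F_m(\wedge^2\rho_t)\le m(\Lambda_2^\na+2\eta)T$ for small $t$. For distinct $x=[u]$, $y=[v]$ with $u,v$ unit vectors, and $A=\rho_t(\gamma_m)$, set
\[
Y=\frac1T\log\frac{\dist(Ax,Ay)}{\dist(x,y)}\le\frac1T\log\frac{\lVert\wedge^2A\rVert}{\lVert Au\rVert\lVert Av\rVert}.
\]
We get $\esp Y\le-4m\eta$, and $|Y|\le C|\gamma_m|$ with $C$ independent of $t,x,y$. Since $e^{qY}\le1+qY+q^2Y^2e^{q|Y|}$, the exponential moment gives $\esp e^{qY}\le1-2qm\eta$ for all small $q$, uniformly in $t,x,y$.

For a product of fewer than $m$ steps, the corresponding expectation is bounded by a constant. The lemma follows by cutting $\gamma_n$ into independent blocks.
\end{proof}

\begin{lemm}\label{l:holder}
Let $\varphi_t([u])=\sum_g\mu(g)\log(\lVert\rho_t(g)u\rVert/\lVert u\rVert)$. If $q$ is small enough, then
\[|\varphi_t(x)-\varphi_t(y)|\le CT\dist(x,y)^{q/T}.\]
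\end{lemm}

\begin{proof}
Choose unit representatives $u,v$ of $x,y$ with $\lVert u-v\rVert\le2\dist(x,y)$. Let $A=\rho_t(g)$ and $h=L(\rho_t)|g|\le CT|g|$. Then
\begin{align*}
\bigl|\log\lVert Au\rVert-\log\lVert Av\rVert\bigr|
&\le\min\bigl(2h,\ 2e^{2h}\dist(x,y)\bigr)\\
&\le(1+2h)\bigl(2e^{2h}\dist(x,y)\bigr)^{q/T}\\
&\le2(1+2CT|g|)\,e^{2Cq|g|}\dist(x,y)^{q/T}.
\end{align*}
It remains to sum over $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:contraction}]
As in \cite{Klo}, push a coupling of $\nu$ and $\nu'$ forward by the same random map $\rho_t(\gamma_n)$ in both coordinates. The result couples $\opL_t^{*n}\nu$ and $\opL_t^{*n}\nu'$, so Lemma~\ref{l:average} gives \eqref{e:contraction}. A stationary measure $\nu_t$ exists by compactness, and it is unique by \eqref{e:contraction}.

For every unit vector $u$, we have
\[\esp\log\lVert\rho_t(\gamma_{n+1})u\rVert-\esp\log\lVert\rho_t(\gamma_n)u\rVert=\int\varphi_t\dd(\opL_t^{*n}\delta_{[u]}).\]
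By \eqref{e:duality}, \eqref{e:contraction} and Lemma~\ref{l:holder}, this is within $CT\theta^n$ of $\int\varphi_t\dd\nu_t$. So $\frac1n\esp\log\lVert\rho_t(\gamma_n)u\rVert\to\int\varphi_t\dd\nu_t$ uniformly in $u$. The average of $\log\lVert Au\rVert$ over the unit sphere differs from $\log\lVert A\rVert$ by a bounded amount, so this limit is $\lambda_1(\rho_t)$. Taking $u=e_1$ gives \eqref{e:increment}.
\end{proof}

\subsection{The limit of the stationary measures}

For $\gamma\in\Gamma$, define $o(\gamma)\in\mathbb{Z}$ and $c(\gamma)\in\C^d\setminus\{0\}$ by
\[\rho_t(\gamma)e_1=t^{o(\gamma)}\bigl(c(\gamma)+O(t)\bigr).\]
Let $m_n$ be the law of $[c(\gamma_n)]$. For fixed $n$, we have $\opL_t^{*n}\delta_{x_0}\to m_n$ weakly as $t\to0$. Uniform contraction allows us to exchange the limits in $n$ and $t$; for $\SL_2$ the conclusion is proved in \cite{DF}.

\begin{coro}\label{c:measure}
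Assume \eqref{e:hyp}. As $t\to0$, the measure $\nu_t$ converges to a purely atomic probability measure $\nu_0$. More precisely, for all $n$,
\begin{equation}\label{e:measure}
\wass_1(\nu_t,\nu_0)\le C\theta^n+\wass_1(\opL_t^{*n}\delta_{x_0},m_n).
\end{equation}
\end{coro}

\begin{proof}
Let $g$ have law $\mu$ and be independent of $\gamma_n$. By Lemma~\ref{l:average},
\[\esp\dist\bigl(\rho_t(\gamma_n)x_0,\rho_t(\gamma_ng)x_0\bigr)^{q/T}\le C\theta^n.\]
On the event $[c(\gamma_n)]\ne[c(\gamma_ng)]$, the integrand tends to $1$ as $t\to0$. By Fatou's lemma this event has probability at most $C\theta^n$. Since $\gamma_ng$ has the law of $\gamma_{n+1}$, the atomic measures $m_n$ converge in total variation, at rate $O(\theta^n)$, to an atomic measure $\nu_0$. Now \eqref{e:measure} follows from \eqref{e:contraction} and $\wass_1\le\wass_\alpha$. Let $t\to0$ and then $n\to\infty$.
\end{proof}

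\section{The error term}\label{s:error}

\subsection{Algebraic families}

By \eqref{e:increment}, a product of length $\varepsilon T$ determines $\lambda_1(\rho_t)$ up to a power of $|t|$. For an algebraic family, such a product is still well approximated by its leading term.

\begin{theo}\label{th:error}
Assume that $\mu$ has an exponential moment and that $\rho$ is algebraic. If $p=d$ or $\lambda_p^\na>\lambda_{p+1}^\na$, there are $\beta\in\mathbb{R}$ and $\kappa>0$ such that
\begin{equation}\label{e:error}
\Lambda_p(\rho_t)=\Lambda_p^\na T+\beta+O(|t|^\kappa).
\end{equation}
For every $p$, the difference $\lambda_p(\rho_t)-\lambda_p^\na T$ is bounded near $0$. If \eqref{e:hyp} holds, then also $\wass_1(\nu_t,\nu_0)=O(|t|^\kappa)$ for some $\kappa>0$.
\end{theo}

We use Eisenstein's theorem \cite[\S11.4]{BG}: if a power series $\sum c_jt^j$ is algebraic over $\Qb(t)$, its coefficients lie in a number field, and there is an integer $D\ge1$ such that every $D^{j+1}c_j$ is an algebraic integer. The Galois conjugates of the series are again algebraic, hence convergent.

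\begin{lemm}\label{l:liouville}
If $\rho$ is algebraic, there is $C_0$ such that for all $\gamma\in\Gamma$, with $h=1+|\gamma|$, we have $|o(\gamma)|\le C_0h$, $\bigl|\log\lVert c(\gamma)\rVert\bigr|\le C_0h$, and
\[
\lVert t^{-o(\gamma)}\rho_t(\gamma)e_1-c(\gamma)\rVert\le|t|\,e^{C_0h}\lVert c(\gamma)\rVert\qquad\text{for }0<|t|\le e^{-C_0h}.
\]
\end{lemm}

\begin{proof}
Choose $b\in\mathbb{N}$ such that the matrices $t^b\rho(s)$, $s\in S$, are holomorphic at $0$. Choose a number field $F$ and an integer $D$ that work for all their entries in Eisenstein's theorem. Choose $R\ge2$ such that all Galois conjugates of these matrices are holomorphic, and of norm at most $R$, on the disc $|t|\le1/R$.

Let $l=|\gamma|$ and write $t^{bl}\rho(\gamma)e_1=\sum_{j\ge0}a_jt^j$. Then $D^{j+l}a_j$ has integral coordinates. By Cauchy's estimate, all conjugates of $a_j$ have norm at most $R^{j+l}$.

The first non-zero coefficient is $a_{j_0}=c(\gamma)$, with $j_0=o(\gamma)+bl$. Since $e_1=\rho(\gamma^{-1})\rho(\gamma)e_1$ and $\rho(\gamma^{-1})$ has a pole of order at most $bl$, we have $o(\gamma)\le bl$. Thus $0\le j_0\le2bl$. The product of the conjugates of a non-zero algebraic integer has modulus at least $1$, so
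\[(DR)^{-[F:\mathbb{Q}](j_0+l)}\le\lVert c(\gamma)\rVert\le R^{j_0+l}.\]
Finally, $\sum_{j>j_0}\lVert a_j\rVert|t|^{j-j_0}\le2R^{j_0+l+1}|t|$ for $|t|\le1/(2R)$.
\end{proof}

Set $A_n=-\esp\,o(\gamma_n)$ and $B_n=\esp\log\lVert c(\gamma_n)\rVert$.

\begin{lemm}\label{l:finite}
If $\rho$ is algebraic and $\mu$ has an exponential moment, there are $\varepsilon,\kappa_0,C>0$ such that, for all small $t$ and all $n\le\varepsilon T$,
\[
|G_n(t)-A_nT-B_n|\le C|t|^{\kappa_0},\qquad\wass_1(\opL_t^{*n}\delta_{x_0},m_n)\le C|t|^{\kappa_0}.
\]
\end{lemm}

\begin{proof}
Let $h_n=1+|\gamma_n|$, and let $\Omega$ be the event $C_0h_n\le T/2$. On $\Omega$, Lemma~\ref{l:liouville} gives
\[
\log\lVert\rho_t(\gamma_n)e_1\rVert=-o(\gamma_n)T+\log\lVert c(\gamma_n)\rVert+O(|t|^{1/2})
\]
and $\dist(\rho_t(\gamma_n)x_0,[c(\gamma_n)])\le|t|^{1/2}$. Outside $\Omega$, the first error is at most $CTh_n$ and the distance is at most $1$.

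With $M=\sum e^{\xi|g|}\mu(g)$, we have $\esp e^{\xi h_n}\le e^\xi M^n$. Hence
\[\esp[h_n\mathbf{1}_{\Omega^c}]\le CM^ne^{-\xi T/(4C_0)}.\]
If $\varepsilon\log M\le\xi/(8C_0)$ and $n\le\varepsilon T$, this is at most $C|t|^{\xi/(8C_0)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:error}]
\emph{The irreducible case.} If $d=1$, then $\lambda_1(\rho_t)=G_1(t)$, and \eqref{e:error} follows from Lemma~\ref{l:finite}. Assume now \eqref{e:hyp} and $p=1$. Set $a_n=A_{n+1}-A_n$ and $b_n=B_{n+1}-B_n$. By \eqref{e:increment} and Lemma~\ref{l:finite},
\begin{equation}\label{e:affine}
|\lambda_1(\rho_t)-a_nT-b_n|\le C\bigl(T\theta^n+e^{-\kappa_0T}\bigr)\qquad\text{whenever }n+1\le\varepsilon T.
\end{equation}
For large $n$, compare \eqref{e:affine} for $n$ and $n+1$ at the point $t=e^{-T}$, for each of the two values $T=(n+2)/\varepsilon$ and $T=2(n+2)/\varepsilon$. For some $\theta_1<1$, both values satisfy
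\[|(a_{n+1}-a_n)T+(b_{n+1}-b_n)|\le C\theta_1^n .\]
An affine function that is exponentially small at these two points has exponentially small coefficients. So $a_n\to a$ and $b_n\to\beta$ exponentially fast.

Taking $n=\lfloor\varepsilon T\rfloor-1$ in \eqref{e:affine} gives $\lambda_1(\rho_t)=aT+\beta+O(|t|^\kappa)$, and $a=\lambda_1^\na$ by Corollary~\ref{c:limit}. The same choice of $n$ in \eqref{e:measure} and Lemma~\ref{l:finite} gives the bound on $\wass_1(\nu_t,\nu_0)$.

\emph{The general case of \eqref{e:error}.} If $p=d$, apply the one-dimensional case to $\det\rho$. Otherwise, the two top exponents of $\wedge^p\rho_t$ are $\Lambda_p(\rho_t)$ and $\Lambda_{p-1}(\rho_t)+\lambda_{p+1}(\rho_t)$. By Corollary~\ref{c:limit} the same relation holds for the non-Archimedean exponents. Replacing $\rho$ by $\wedge^p\rho$, we may assume that $p=1$ and $\lambda_1^\na>\lambda_2^\na$.

Over the algebraic closure of $\Qb(t)$, conjugate $\rho$ to a block triangular form with irreducible diagonal blocks. By Puiseux's theorem, the entries involved become meromorphic after substituting a power of a new variable for $t$. This substitution affects \eqref{e:error} only through the value of $\kappa$, and conjugation does not change the exponents. So we may assume that $\rho$ is block triangular, with diagonal blocks that are algebraic meromorphic families. By Burnside's theorem, each block spans its matrix algebra.

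By Lemma~\ref{l:blocks}, some block $\sigma$ has $\lambda_1^\na(\sigma)=\lambda_1^\na(\rho)$. The representation $\wedge^2\rho$ is block triangular, and its diagonal blocks include $\wedge^2\sigma$ and $\sigma\otimes\sigma'$ for every other block $\sigma'$. Their top exponents are therefore at most $\Lambda_2^\na(\rho)<2\lambda_1^\na(\sigma)$. It follows that $\sigma$ either has dimension one or satisfies \eqref{e:hyp}, and that $\lambda_1^\na(\sigma')<\lambda_1^\na(\sigma)$ for every other block. By Corollary~\ref{c:limit} and Lemma~\ref{l:blocks}, $\lambda_1(\rho_t)=\lambda_1(\sigma_t)$ for small $t$. The irreducible case now applies.

\emph{Boundedness.} Let $E_p(t)=\Lambda_p(\rho_t)-\Lambda_p^\na T$, with $E_0=0$. On a punctured disc, $\Lambda_p(\rho_t)$ is the decreasing limit of the subharmonic functions $2^{-j}F_{2^j}(\wedge^p\rho_t)$. So $E_p$ is subharmonic, and it is $o(T)$ by Corollary~\ref{c:limit}. For each $\eta>0$, the subharmonic function $E_p-\eta T$ tends to $-\infty$ at $0$. The maximum principle, followed by $\eta\to0$, shows that $E_p$ is bounded above near $0$.

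For the lower bound, call $p$ a vertex if $p\in\{0,d\}$ or $\lambda_p^\na>\lambda_{p+1}^\na$. At vertices, $E_p$ is bounded by \eqref{e:error}. Between consecutive vertices $p'<p''$, the sequence $\Lambda_p^\na$ is affine in $p$, while $\Lambda_p(\rho_t)$ is concave in $p$. Hence $E_p\ge\min(E_{p'},E_{p''})$ for $p'<p<p''$. So every $E_p$ is bounded, and so is $E_p-E_{p-1}$.
\end{proof}

\subsection{A Liouville rotation}

Without algebraicity, the leading coefficients $c(\gamma)$ can be arbitrarily small, and the conclusion fails. The following example adapts a construction of Avila and Bochi \cite{AB}, who multiply a projection and a rotation at random.

Let $\Gamma$ be the free group on $a,b$, and let $\mu$ be uniform on $\{a^{\pm1},b^{\pm1}\}$. Let $R_\vartheta$ be the rotation of angle $\vartheta$, with $\vartheta/\pi$ irrational, and set
\[\rho(a)=\diag(t^{-1},t),\qquad\rho(b)=R_\vartheta .\]
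This family is non-elementary: over $\M$, the element $\rho(a)$ is loxodromic, and $\rho(b)$ maps its pair of fixed points to a disjoint pair.

\begin{prop}\label{p:liouville}
For this family, $\lambda_1^\na=1/4$. If $\sum_{j\ge1}3^{-j}\log|\sin j\vartheta|=-\infty$, then $\lambda_1(\rho_t)-T/4\to-\infty$ as $t\to0$.
\end{prop}

The condition holds as soon as $|\sin j\vartheta|<\exp(-3^j)$ for infinitely many $j$, hence for a residual set of angles.

\begin{proof}
Let $w_l$ be a uniformly chosen reduced word of length $l$. Given its length, $\gamma_n$ is uniform among reduced words, and $|\gamma_n|/n\to1/2$ in $L^1$. Prefixes and suffixes of $w_l$ are uniform, so $\esp\log\lVert\rho(w_l)\rVert$ is subadditive in $l$. Therefore, over $\C$ as well as over $\M$,
\begin{equation}\label{e:free}
\lambda_1=\frac12\inf_{l\ge1}\frac1l\,\esp\log\lVert\rho(w_l)\rVert .
\end{equation}

Associate to the letters $a$, $a^{-1}$, $b^{\pm1}$ the matrices $\diag(1,t^2)$, $\diag(t^2,1)$, $R_{\pm\vartheta}$. Let $U_t(w)$ be their product along a reduced word $w$. Then $\rho_t(w)=t^{-k(w)}U_t(w)$, where $k(w)$ counts the letters $a^{\pm1}$, and $\esp k(w_l)=l/2$. No entry of $R_{j\vartheta}$ vanishes for $j\ne0$, so $U_0(w)\ne0$ for every reduced word. By \eqref{e:free} we obtain $\lambda_1^\na=1/4$ and, for each $l$,
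\[
\limsup_{t\to0}\bigl(\lambda_1(\rho_t)-T/4\bigr)\le\frac1{2l}\,\esp\log\lVert U_0(w_l)\rVert .
\]

All factors of $U_0(w)$ have norm $1$, and $\lVert U_0(ab^ja^{-1})\rVert=|\sin j\vartheta|$. Distinct occurrences of subwords $ab^ja^{-1}$ with $j\ge1$ cannot overlap. Such a subword occurs at a given admissible position of $w_l$ with probability $\frac14\,3^{-j-1}$. Hence
\[
\frac1l\,\esp\log\lVert U_0(w_l)\rVert\le\sum_{j=1}^{l-2}\frac{l-j-1}{l}\cdot\frac{\log|\sin j\vartheta|}{4\cdot3^{j+1}} .
\]
By monotone convergence, the right-hand side tends to $-\infty$ as $l\to\infty$.
\end{proof}

By contrast, if $\cos\vartheta$ is algebraic, Theorem~\ref{th:error} shows that the error term of this same family converges at a H\"older rate. One case remains undecided.

\begin{prob}
Let $\rho$ be algebraic, let $\mu$ have an exponential moment, and suppose that $\lambda_p^\na=\lambda_{p+1}^\na$. Does the bounded function $\Lambda_p(\rho_t)-\Lambda_p^\na T$ have a limit as $t\to0$?
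\end{prob}

\end{document}
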